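\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\bf Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\pp}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
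\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ax}{Ax}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}

\title{Random walks on subgroups of the Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the Poisson boundary of generating random walks with finite first moment on every finitely generated subgroup of the complex plane Cremona group that has no infinite solvable normal subgroup. The main new case is that of groups preserving a pencil of rational curves, where the boundary is a space of limit configurations in a product of trees. We deduce it from a criterion for groups of semilinear maps over fields with a product formula. The criterion needs neither discreteness nor local compactness, and it also applies in higher dimension.
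\end{abstract}

\maketitle

\section{Introduction}

The Poisson boundary of a random walk on a group is a measure space which records the behavior of sample paths at infinity, and which parametrizes the bounded harmonic functions. It was computed for free groups by Dynkin and Maljutov \cite{DM} and for semisimple Lie groups by Furstenberg \cite{Fu63}, who went on to use it in the study of lattices \cite{Fu71}.

When a group comes with a geometric action, its random walks often converge to some object at infinity. The \emph{identification problem} asks for such a limit whose law is the whole Poisson boundary. The main tool is the entropy theory of Kaimanovich--Vershik \cite{KV}, Derriennic \cite{De} and Kaimanovich \cite{Ka}. It has given answers for hyperbolic groups and discrete subgroups of semisimple Lie groups \cite{Le,Ka}, for discrete groups of isometries of nonpositively curved spaces \cite{KM}, for groups of rational matrices \cite{BS}, and for wreath products \cite{LP,FS}.

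We consider this problem for subgroups of the \emph{Cremona group} $\Bir(\PP^2)$, the group of birational transformations of the complex projective plane. This group acts on an infinite-dimensional hyperbolic space $\HH$ \cite{Ca}. Maher and Tiozzo \cite{MT21} proved that $\partial\HH$ is the Poisson boundary of the non-elementary subgroups which contain a WPD element, and their moment assumption was removed in \cite{CFFT}. See \cite{Ne} for recent applications to equidistribution.

These results leave out the subgroups which fix a point of $\HH$ or of $\partial\HH$. The main source of such groups is the \emph{Jonqui\`eres group}
$$
\J=\left\{(t,y)\mapsto\left(\frac{at+b}{ct+d},\ \frac{A(t)y+B(t)}{C(t)y+D(t)}\right)\right\}\simeq\PGL_2(\C(t))\rtimes\PGL_2(\C),
$$
which is the stabilizer of a pencil of lines. Its finitely generated subgroups include wreath products and non-linear groups \cite{Co}, and to our knowledge no general description of their Poisson boundaries was available.

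In this paper we solve the identification problem for all finitely generated subgroups of $\Bir(\PP^2)$ without infinite solvable normal subgroups. A measure is called \emph{generating} if its support generates the group as a semigroup, and moments refer to a word metric.

\begin{theorem}\label{thm:cremona}
Let $\Gamma$ be a finitely generated subgroup of $\Bir(\PP^2)$ with no infinite solvable normal subgroup, and let $\mu$ be a generating measure with finite first moment. Then one of the following holds.
\begin{enumerate}
\item The group $\Gamma$ is non-elementary and contains a WPD element. The Poisson boundary is $\partial\HH$ with the hitting measure.
\item The group $\Gamma$ is conjugate to a subgroup of $\J$ as in Theorem \ref{thm:jonq} below. The Poisson boundary is the space of limit configurations.
\item The group $\Gamma$ has a complex linear representation with finite kernel. After passing to a finite index subgroup, the Poisson boundary is a finite product of flag varieties, over $\R$ and over complete discretely valued fields, with the law of the limit flags.
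\end{enumerate}
\end{theorem}

The identification in case (1) is the theorem of Maher and Tiozzo. In case (3) we use \cite{BS} when the traces are algebraic, and we prove the rest.

Let us describe the boundary in case (2). To each point $p$ of the base $\PP^1$ corresponds the Bruhat--Tits tree $X_p$ of the valuation at $p$. Its edges are elementary transformations of the fiber over $p$, and it has a base vertex $o_p$. The group $\J$ acts on the restricted product of these trees, permuting the factors \cite{LPU}. We will see that a random walk, read in the tree $X_p$, either stabilizes at a vertex, or converges to an end, or has zero speed. The family $\xi=(\xi_p)$ of the limits in the first two cases is the \emph{limit configuration} (Definition \ref{def:xi}). For $a\in\PGL_2$ we write $\varphi(a)=\tr(a)^2/\det(a)$.

\begin{theorem}\label{thm:jonq}
Let $\Gamma$ be a finitely generated subgroup of $\J$. Suppose that $N=\Gamma\cap\PGL_2(\C(t))$ is not virtually solvable, and that $\varphi(a)\notin\C$ for some $a\in N$. Then, for every generating measure $\mu$ with finite first moment, the space of limit configurations with the law of $\xi$ is the Poisson boundary of $(\Gamma,\mu)$.
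\end{theorem}

Nothing is assumed about the action on the base, and no description of the boundary of $\Gamma/N$ is needed.

Both theorems rest on a criterion for groups of semilinear maps. Here $K$ is a countable field with a set $M$ of discrete valuations satisfying a product formula, and trees are replaced by buildings (see Section \ref{S:fields}).

\begin{theorem}\label{thm:semi}
Let $\Gamma$ be a finitely generated subgroup of the semidirect product $\PGL_d(K)\rtimes\Aut(K,M)$, let $N=\Gamma\cap\PGL_d(K)$ and $Q=\Gamma/N$, and let $\mu$ be a generating measure with finite first moment. Assume that:
\begin{enumerate}
\item[(A)] every non-trivial normal subgroup of $\Gamma$ contained in $N$ is absolutely irreducible on $K^d$;
\item[(B)] the random walk has positive drift in the restricted product of the buildings.
\end{enumerate}
Let $\beta$ be the point of the Poisson boundary of $Q$ defined by the projected walk. Then the pair $(\xi,\beta)$ is the Poisson boundary of $(\Gamma,\mu)$.
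\end{theorem}

The buildings are usually not locally finite and their vertex stabilizers are usually infinite, so one cannot count group elements near a ray. We proceed in two steps instead. First, the position of the walk on the ray to $\xi_p$ is given approximately by the number of times the walk has visited the fiber over $p$. These numbers have sublinear entropy, so they locate the walk up to a sublinear error. Second, the matrices which almost fix both ends of a long segment generate a proper subalgebra. Intersecting these subalgebras along a random path leaves no non-trivial element of $N$, and this turns the approximate position into an exact one.

The idea of locating a walk on its limit ray by a count of small entropy is due to Forghani and Tiozzo \cite{FT}, and was developed in \cite{CFFT}. The use of a coarse trajectory in the base comes from the work of Lyons--Peres \cite{LP} and Frisch--Silva \cite{FS} on wreath products.

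The criterion can be iterated. Let $\J_n$ be the group of birational maps of $\C^n$ whose $i$-th coordinate is a M\"obius function of $t_i$ with coefficients in $\C(t_1,\dots,t_{i-1})$.

\begin{corollary}\label{cor:higher}
Let $\Gamma<\J_n$ be finitely generated, with $n\ge2$, and let $\Gamma_i$ be its image in $\J_i$. Suppose that for $2\le i\le n$ the kernel of $\Gamma_i\to\Gamma_{i-1}$ is not virtually solvable, and contains an element $a$ such that $\varphi(a)$ depends on $t_{i-1}$. Then, for every generating measure with finite first moment, the limit configurations of $\Gamma_2,\dots,\Gamma_n$ together form the Poisson boundary.
\end{corollary}

The following examples show the forms that the boundary can take.

\begin{example}\label{ex:1}
Let $\Gamma$ be generated by
$$(t,y+1),\qquad (t,1/y),\qquad (t,ty),\qquad (t+1,y).$$
Then $N$ contains $\PGL_2(\Z)$ and the map $(t,ty)$, so Theorem \ref{thm:jonq} applies. The group is not linear, because $(t+1,y)$ and $(t,y+t^j)$ generate torsion-free nilpotent groups of arbitrarily large class (compare \cite{Co}). If the projected walk on $Q=\Z$ is centered, the boundary is the infinite product $\prod_{p\in\Z\cup\{\infty\}}\partial X_p$. Otherwise, a boundary point consists of an end of $X_\infty$ and a vertex of $X_p$ for each $p\in\Z$.
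\end{example}

\begin{example}
Add the generator $(1/t,y)$ to Example \ref{ex:1}. Now $Q=\PGL_2(\Z)$, and the walk stabilizes in every tree. A boundary point is a configuration of vertices indexed by $\PP^1(\Q)$, as for a lamplighter group.
\end{example}

\begin{example}
Let $\Gamma$ be generated by $(t,y+1)$, $(t,y+t)$, $(t,1/y)$ and any finite set of affine maps of the variable $t$. Only the tree at infinity plays a role, and the boundary is the projective line over a field of Laurent series in $1/t$.
\end{example}

Theorem \ref{thm:cremona} does not treat groups with an infinite solvable normal subgroup. This class contains all infinite finitely generated subgroups of the affine group of $\C$.

\subsection{Structure of the paper}
Section \ref{S:not} collects the facts about entropy and buildings that we use. We construct the limit configuration in Section \ref{S:limit}, and approximate the walk in terms of it in Section \ref{S:approx}. Theorem \ref{thm:semi} is proved in Section \ref{S:semi}, and Theorem \ref{thm:jonq} and Corollary \ref{cor:higher} in Section \ref{S:jonq}. Section \ref{S:lin} deals with linear groups, and Section \ref{S:crem} completes the proof of Theorem \ref{thm:cremona}.

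\section{Notation and background material}\label{S:not}

Throughout, $\Gamma$ is a finitely generated group with word length $|g|$, and $\mu$ is a generating measure with finite first moment. In particular, the entropy $H(\mu)$ is finite. Let $(g_n)_{n\in\Z}$ be independent with law $\mu$, and let $T$ be the shift. For $n\geq0$ we put
$$w_n=g_1\cdots g_n,\qquad w_{-n}=g_0^{-1}g_{-1}^{-1}\cdots g_{-n+1}^{-1},$$
so that $w_n\circ T^k=w_k^{-1}w_{k+n}$ for all $n,k\in\Z$. Replacing $\mu$ by $(\delta_e+\mu)/2$ only reparametrizes the sample paths. This affects neither the Poisson boundary, nor limits, nor the positivity of drifts, so we assume that $\mu(e)>0$.

\subsection{Boundaries and entropy}
A \emph{$\mu$-boundary} is a random variable $B=B(g_1,g_2,\dots)$, with values in a standard Borel $\Gamma$-space, such that $B=g_1(B\circ T)$ almost surely. It defines a quotient of the Poisson boundary, and we say that $B$ \emph{is the Poisson boundary} if the quotient map is an isomorphism. A finite family of $\mu$-boundaries is again a $\mu$-boundary.

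We write $H$ for Shannon entropy and $I$ for mutual information. Since $B=w_n(B\circ T^n)$, the chain rule gives
\begin{equation}\label{eq:info}
H(w_n\mid B)=H(w_n)-n\,I(g_1;B).
\end{equation}

\begin{theorem}[Kaimanovich \cite{Ka}]\label{thm:K}
A $\mu$-boundary $B$ is the Poisson boundary if and only if $H(w_n\mid B)=o(n)$.
\end{theorem}

\begin{lemma}\label{lem:list}
There is a function $\psi$, with $\psi(\delta)\to0$ as $\delta\to0$, with the following property. Let $W$ be a function of $g_1,\dots,g_n$, let $V$ be a random variable, and let $\mathcal C$ be a set determined by $V$. If $\pp(W\in\mathcal C\text{ and }\#\mathcal C\le r)\ge1-\delta$, then
$$H(W\mid V)\le\log(2r)+n\psi(\delta).$$
\end{lemma}

\begin{proof}
Let $F$ be the complementary event, and put $\iota_k=-\log\mu(g_k)$. Conditioning on the indicator of $F$, and using Gibbs' inequality on $F$, we get
$$H(W\mid V)\le\log2+\log r+\E[\iota_1+\dots+\iota_n;F].$$
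For every $A>0$ the last term is at most $n(A\delta+\E[\iota_1;\iota_1>A])$. Let $n\psi(\delta)$ be the infimum of this over $A$.
\end{proof}

Let $q:\Gamma\to Q$ be a quotient map. Put $q_n=q(w_n)$, and let $\beta$ be the point of the Poisson boundary of $Q$ defined by $(q_n)_{n\ge0}$. As $q_{jL}^{-1}\beta$ is the boundary point of the shifted walk, the chain rule and Theorem \ref{thm:K} give
\begin{equation}\label{eq:coarse}
H(q_L,q_{2L},\dots,q_{jL}\mid\beta)\le j\,H(q_L\mid\beta),\qquad H(q_L\mid\beta)=o(L).
\end{equation}

\begin{lemma}\label{lem:drop}
Let $B$ be a $\mu$-boundary such that $H(q_n\mid B)=o(n)$. If $(B,\beta)$ is the Poisson boundary, then so is $B$.
\end{lemma}

\begin{proof}
Given $g_1,\dots,g_{i-1}$, the triple $(g_i,\,q_{i-1}^{-1}q_n,\,w_{i-1}^{-1}B)$ is distributed as $(g_1,q_{n-i+1},B)$. By the chain rule,
$$H(q_n\mid B)=I(g_1,\dots,g_n;q_n\mid B)=\sum_{i=1}^nI(g_1;q_i\mid B),$$
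so $\liminf_iI(g_1;q_i\mid B)=0$. If $\beta'$ is a function of $\beta$ with finitely many values, then
$$I(g_1;\beta'\mid B)\le I(g_1;q_i\mid B)+H(\beta'\mid q_i).$$
The last term tends to $0$, by the Markov property and martingale convergence. Hence $I(g_1;\beta\mid B)=0$. By \eqref{eq:info} we get $H(w_n\mid B)=H(w_n\mid B,\beta)$, and Theorem \ref{thm:K} applies.
\end{proof}

\subsection{Fields with a product formula}\label{S:fields}
Let $K$ be a countable field, and let $M$ be a set of valuations $v:K^\times\to\R$, each with non-trivial discrete image. We say that $M$ satisfies a \emph{product formula} if, for each $x\in K^\times$, we have $v(x)=0$ for all but finitely many $v$, and $\sum_vv(x)=0$. The basic example is a function field in one variable over any constant field, with the valuations $\deg(P)\ord_P$.

Let $\Aut(K,M)$ be the group of automorphisms $\sigma$ of $K$ which permute $M$ by $\sigma v=v\circ\sigma^{-1}$. For $d\geq 2$, the group $\PGL_d(K)\rtimes\Aut(K,M)$ consists of semilinear bijections of $K^d$ modulo scalars. It acts by conjugation on the matrix algebra $\Mat_d(K)$, and this action takes $K$-subspaces and $K$-subalgebras to ones of the same dimension. When we speak of the subspace or the subalgebra generated by elements of $\PGL_d(K)$, we mean the one generated by their lifts. Thus a subgroup is absolutely irreducible if and only if it spans $\Mat_d(K)$.

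\subsection{Buildings}
Let $K_v$ be the completion of $K$ for $|x|_v=e^{-v(x)}$. Let $X_v$ be the set of ultrametric norms on $K_v^d$ modulo scaling, and let $o_v$ be the class of the maximum norm. Any two norms $\alpha,\alpha'$ have a common orthogonal basis $(e_i)$. Put $c_i=\log(\alpha'(e_i)/\alpha(e_i))$, and let $d_v(\alpha,\alpha')$ be the Euclidean norm of $(c_i)$ in $\R^d/\R(1,\dots,1)$. It is comparable to
$$\rho_v(\alpha,\alpha')=\max_ic_i-\min_ic_i,$$
with constants depending only on $d$.

The space $(X_v,d_v)$ is the Bruhat--Tits building of $\PGL_d(K_v)$; see \cite{Pa}. It is a complete separable CAT(0) space, and the orbits of $\PGL_d(K_v)$ in $\partial X_v$ are flag varieties. For $d=2$ it is a tree with boundary $\PP^1(K_v)$.

A semilinear map $g$ induces isometries $X_v\to X_{gv}$. It therefore acts isometrically on the \emph{restricted product}
$$\X=\Big\{x\in\prod_vX_v:\ x_v=o_v\text{ for almost all }v\Big\},\qquad D(x,y)=\sum_vd_v(x_v,y_v).$$
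With $o=(o_v)$, we put
$$\ell_v(g)=d_v(o_v,(go)_v),\qquad\ell(g)=D(o,go),\qquad\supp g=\{v:\ell_v(g)\ne0\}.$$

From here to the end of Section \ref{S:jonq}, $\Gamma$ is a subgroup of $\PGL_d(K)\rtimes\Aut(K,M)$, and $N=\Gamma\cap\PGL_d(K)$, $Q=\Gamma/N$. The group $\Gamma$ acts on $M$ through $Q$. Since $\supp(gh)\subset\supp g\cup g\supp h$, both $\ell(g)$ and $\#\supp g$ are $O(|g|)$, and finitely many orbits in $M$ contain all the sets $\supp g$. The \emph{drift} is the almost sure and $L^1$ limit $\la=\lim\ell(w_n)/n$.

\section{Limit configurations}\label{S:limit}

For $v\in M$ put $x_n(v)=(w_no)_v$ and $f(v)=\E\,\ell_v(g_1)$. Then $\sum_vf(v)<\infty$, and
\begin{equation}\label{eq:step}
d_v(x_n(v),x_{n+1}(v))=\ell_{w_n^{-1}v}(g_{n+1}).
\end{equation}
The sequence $w_n^{-1}v$ is a Markov chain on $M$ which preserves the counting measure. Its time reversal moves from $v$ to $gv$ with probability $\mu(g)$. Both chains are irreducible and aperiodic on each orbit. We call an orbit, and each of its points, \emph{transient} or \emph{recurrent} if these chains are transient or recurrent on it.

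The points $x_n(v)$ are vertices. For each orbit $O$ there is $c_O>0$ such that distinct vertices of $X_v$, $v\in O$, are at distance at least $c_O$.

\begin{lemma}\label{lem:trans}
If $v$ is transient, then almost surely $x_n(v)$ is eventually equal to a vertex $\xi_v$, and $\E\,d_v(x_n(v),\xi_v)\to0$.
\end{lemma}

\begin{proof}
Let $G(v,u)=\sum_n\pp(w_n^{-1}v=u)$. This is also the expected number of visits to $v$ of the reversed chain started at $u$, so $G(v,u)\le G(v,v)$. By \eqref{eq:step}, the expected total length of the path $(x_n(v))_{n\ge0}$ is $\sum_uG(v,u)f(u)<\infty$.
\end{proof}

For recurrent orbits we use the following law of large numbers.

\begin{theorem}[Karlsson--Margulis \cite{KM}]\label{thm:KM}
Let $h_1,h_2,\dots$ be independent, identically distributed isometries of a complete CAT(0) space, with $\E\,d(x,h_1x)<\infty$. Then $d(x,h_1\cdots h_jx)/j$ converges almost surely to a constant $a$. If $a>0$, there is almost surely a unique geodesic ray $\gamma$ from $x$ such that $d(h_1\cdots h_jx,\gamma(aj))=o(j)$.
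\end{theorem}

Let $u$ be recurrent. Let $0=\tau_0<\tau_1<\cdots$ be the times $k\geq0$ with $w_k^{-1}u=u$, and let $\nu_m$ be the number of these times in $[0,m]$. The sequence $w_{\tau_j}$ is a random walk on the stabilizer $\Gamma_u$, with a generating step distribution.

Let $\Delta_j$ be the length of the path $x_k(u)$ between the times $\tau_{j-1}$ and $\tau_j$. The $\Delta_j$ are independent and identically distributed. Because the counting measure is invariant, an excursion from $u$ visits each point of the orbit once on average. Hence $\E\Delta_1=\sum_{v\in\Gamma u}f(v)<\infty$, and Theorem \ref{thm:KM} applies to the walk $w_{\tau_j}$ on $X_u$. We denote its speed by $\la_u$ and its ray by $\gamma_u$. If $\la_u=0$, we let $\gamma_u$ be the constant path $o_u$.

\begin{lemma}\label{lem:rec}
The error $\epsilon_m=d_u(x_m(u),\gamma_u(\la_u\nu_m))$ satisfies $\epsilon_m=o(\nu_m)$ almost surely, and $\E\epsilon_m=o(\E\nu_m)$.
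\end{lemma}

\begin{proof}
Write $\nu=\nu_m$, so that $\tau_{\nu-1}\le m<\tau_\nu$ and $d_u(x_m(u),x_{\tau_\nu}(u))\le\Delta_\nu$. Almost surely $\nu_m\to\infty$ and $\Delta_j=o(j)$, so the first claim follows from Theorem \ref{thm:KM}.

We also have $\epsilon_m\le\Delta_1+\dots+\Delta_\nu+\la_u\nu$. Thus, for any $A>0$,
$$\epsilon_m\le\nu\min(\epsilon_m/\nu,\,A+\la_u)+\sum_{j\le\nu}\Delta_j1_{\Delta_j>A}.$$
The Markov property gives $\E\nu^2\le2(\E\nu)^2$. By Cauchy--Schwarz and dominated convergence, the first term has expectation $o(\E\nu)$. By Wald's identity, the second has expectation $\E\nu\cdot\E[\Delta_1;\Delta_1>A]$. Now let $A\to\infty$.
\end{proof}

If $\la_u>0$, the lemma shows that $x_n(u)$ converges in $\partial X_u$. The same then holds for every $v$ in the orbit of $u$, as we see by applying the Markov property at the first time that $w_k^{-1}v=u$.

\begin{definition}\label{def:xi}
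An orbit in $M$ is \emph{active} if it is transient, or if it is recurrent and contains a point $u$ with $\la_u>0$. The \emph{limit configuration} is the family $\xi=(\xi_v)$, indexed by the points of the active orbits, where $\xi_v=\lim_{n\to+\infty}x_n(v)\in X_v\cup\partial X_v$.
\end{definition}

By construction, $\xi$ is a $\mu$-boundary.

\section{Approximation by counting visits}\label{S:approx}

In this section we recover the point $w_no$ from $\xi$ up to a small linear error. Fix an integer $L\ge1$, and let
$$\qq_n=(q_L,q_{2L},\dots,q_{\lfloor n/L\rfloor L})$$
be the \emph{coarse trajectory} in the base.

\begin{proposition}\label{prop:approx}
For every $\eps>0$ there are discrete random variables $Y_n$, and random points $z_n\in\X$ determined by $(\xi,\qq_n,Y_n)$, such that
$$H(Y_n\mid\qq_n)=o(n),\qquad\limsup_n\frac1n\,\E\,D(w_no,z_n)\le\eps.$$
Moreover, $\la\ge\la_u$ for every recurrent $u$.
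\end{proposition}

\begin{proof}
Outside finitely many orbits we have $x_n(v)=o_v$, and there we put $z_n(v)=o_v$. It remains to treat a single orbit $O$.

\emph{Transient orbits.} We have $\sum_{v\in O}\sum_{k<L}\E f(w_k^{-1}v)=L\sum_{v\in O}f(v)<\infty$. Choose a finite set $F\subset O$ such that the terms with $v\notin F$ contribute at most $\eps$. Let $V_n=\bigcup_{0\le iL\le n}q_{iL}F$. Put $z_n(v)=\xi_v$ if $v\in V_n$, and $z_n(v)=o_v$ otherwise.

If $v\notin V_n$, then $w_{iL}^{-1}v\notin F$ for all $iL\le n$. Applying \eqref{eq:step} in each block of $L$ steps, we see that these $v$ contribute at most $\eps(n/L+1)$ to the expected error. The points of $V_n$ contribute at most
$$\sum_{0\le iL\le n}\ \sum_{u\in F}\E\,d_u(x_{n-iL}(u),\xi_u),$$
which is $o(n)$ by Lemma \ref{lem:trans}. No variable $Y_n$ is needed here.

\emph{Recurrent orbits.} Fix $u\in O$, with $\la_u>0$ if $O$ is active. For $v\in O$, let $\gamma_v$ be the ray from $o_v$ to $\xi_v$ if $\la_u>0$, and the constant path otherwise. Define
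$$t_v=\min\{iL:\ i\geq 0,\ q_{iL}u=v\},\qquad W_n=\{v:t_v\le n\}.$$
The set $W_n$ is determined by $\qq_n$. For $v\in W_n$ put
$$Y_n(v)=\#\{k\in[t_v,n]:q_ku=v\},\qquad z_n(v)=\gamma_v(\la_uY_n(v)),$$
and for $v\notin W_n$ put $z_n(v)=o_v$. Each time $k$ is counted at most once, so
\begin{equation}\label{eq:total}
\sum_{v\in W_n}Y_n(v)\le n+1,\quad\text{with equality if }L=1.
\end{equation}

The $L$-th power of the reversed chain is irreducible and recurrent. Hence, for each $u'\in O$,
$$\pi_k(u'):=\pp(t_{q_ku'}>k)=\pp(g_{iL+1}\cdots g_ku'\ne u\text{ for all }0\leq iL\le k)$$
tends to $0$ as $k\to\infty$. For the same reason, the probability that $q_{iL}u$ differs from all $q_{jL}u$ with $j<i$ tends to $0$. Therefore $\E\#W_n=o(n)$.

Given $W_n$, and for any $s>0$, there are at most $e^{s(n+1)}(1-e^{-s})^{-\#W_n}$ vectors satisfying \eqref{eq:total}. Taking $s$ small, we obtain $H(Y_n\mid\qq_n)=o(n)$.

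We now estimate the error. By \eqref{eq:step} and dominated convergence,
\begin{equation}\label{eq:before}
\sum_{v\in O}\E\,d_v\big(o_v,x_{\min(t_v,n)}(v)\big)\le\sum_{k<n}\sum_{u'\in O}f(u')\pi_k(u')=o(n).
\end{equation}
This takes care of the points outside $W_n$. For $v\in W_n$, restart the walk at the stopping time $t_v$. Two asymptotic rays in a CAT(0) space are never farther apart than their origins, so
$$d_v(x_n(v),z_n(v))\le d_v(o_v,x_{t_v}(v))+\epsilon(v).$$
Here, given $t_v$, the pair $(\epsilon(v),Y_n(v))$ is distributed as the pair $(\epsilon_m,\nu_m)$ of Lemma \ref{lem:rec} with $m=n-t_v$. By that lemma, for every $s>0$ there is $C$ such that $\E\epsilon_m\le s\,\E\nu_m+C$ for all $m$. Using \eqref{eq:total},
$$\E\sum_{v\in W_n}\epsilon(v)\le s(n+1)+C\,\E\#W_n.$$
Together with \eqref{eq:before}, this shows that $O$ contributes $o(n)$ to the expected error.

Finally, take $L=1$ and any recurrent $u$. Then $\sum_{v\in O}d_v(o_v,z_n(v))=\la_u(n+1)$ by \eqref{eq:total}, so $\la\ge\la_u$.
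\end{proof}

\section{The criterion for semilinear groups}\label{S:semi}

We now prove Theorem \ref{thm:semi}. The product formula enters only through the next lemma, which is in the spirit of Breuillard's comparisons between heights of conjugate sets of matrices \cite{Br}.

\begin{lemma}\label{lem:disp}
There is a constant $C_d>0$ with the following property. Let $Z\subset\PGL_d(K)$ generate the $K$-algebra $\Mat_d(K)$, and let $x\in\X$. If $D(o,\eta o)\le R$ and $D(x,\eta x)\le R$ for all $\eta\in Z$, then $D(o,x)\le C_dR$.
\end{lemma}

\begin{proof}
Products of at most $d^2$ elements of $Z$ span $\Mat_d(K)$. So there is a basis $\eta_1,\dots,\eta_{d^2}$ of invertible matrices which move $o$ and $x$ by at most $d^2R$. Let $\Delta\in K^\times$ be its determinant with respect to the standard basis.

Fix $v$. For $\alpha\in X_v$, let $\|\cdot\|_\alpha$ be the operator norm, and put
$$s_\alpha(\eta)=\log\|\eta\|_\alpha-\tfrac1d\log|\det\eta|_v.$$
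Computing in a common orthogonal basis of $\alpha$ and $\alpha\circ\eta$, we find $0\le s_\alpha(\eta)\le\rho_v(\alpha,\eta\alpha)$. In the same way, a suitable elementary matrix $m$ in a common orthogonal basis of $o_v$ and $x_v$ satisfies
$$\rho_v(o_v,x_v)=\log\|m\|_{x_v}-\log\|m\|_{o_v}.$$

Write $m=\sum_ic_i\eta_i$ with $c_i\in K_v$. The norm $\|\cdot\|_{o_v}$ is the largest absolute value of an entry, so Cramer's rule gives
$$|c_i|_v\,\|\eta_i\|_{o_v}\le\|m\|_{o_v}\,|\Delta|_v^{-1}\prod_j\|\eta_j\|_{o_v}.$$
Also $\|m\|_{x_v}\le\max_i|c_i|_v\|\eta_i\|_{x_v}$, and $\log\|\eta_i\|_{x_v}-\log\|\eta_i\|_{o_v}\le s_{x_v}(\eta_i)$. Therefore
$$\rho_v(o_v,x_v)\le-\log|\Delta|_v+\sum_j\log\|\eta_j\|_{o_v}+\sum_js_{x_v}(\eta_j).$$
Sum over $v$, and apply the product formula to $\Delta$ and to each $\det\eta_j$. This yields
$$\sum_v\rho_v(o_v,x_v)\le\sum_j\sum_v\big(\rho_v(o_v,\eta_jo_v)+\rho_v(x_v,\eta_jx_v)\big),$$
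and the lemma follows because $\rho_v$ and $d_v$ are comparable.
\end{proof}

The second ingredient is a linear form of the escape lemma of Eskin, Mozes and Oh \cite{EMO}.

\begin{lemma}\label{lem:escape}
Assume \textup{(A)}. There is $c>0$ such that, for every $\eta\in N\setminus\{e\}$ and every proper subalgebra $\mathcal A\subset\Mat_d(K)$,
$$\pp(w_{d^2}^{-1}\,\eta\,w_{d^2}\notin\mathcal A)\ge c.$$
\end{lemma}

\begin{proof}
Choose a finite subset $S$ of the support of $\mu$ which contains $e$ and generates $\Gamma$ as a semigroup. Let $V_j$ be the span of the elements $a^{-1}\eta a$ with $a\in S^j$. These subspaces increase, and $V_{j+1}=\sum_{a\in S}a^{-1}V_ja$. So they are constant from $j=d^2$ on, and $V_{d^2}$ contains all conjugates of $\eta$.

A subalgebra of $\Mat_d(K)$ contains the inverses of its invertible matrices. Thus, if $V_{d^2}\subset\mathcal A$, then $\mathcal A$ contains the normal closure of $\eta$ in $\Gamma$, which contradicts (A). We may therefore take $c=\min_{a\in S}\mu(a)^{d^2}$.
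\end{proof}

\begin{proposition}\label{prop:stab}
Assume \textup{(A)} and \textup{(B)}, and put $\kappa=\la/(2C_d)$. For every $\delta>0$ there is $J$ such that the following holds for all large $m$. With probability at least $1-\delta$, no $\eta\in N\setminus\{e\}$ satisfies
$$D(w_{jm}o,\eta w_{jm}o)\le\kappa m\qquad\text{for all }0\le j\le2J.$$
\end{proposition}

\begin{proof}
For $h\in\Gamma$, let $\mathcal A(h)$ be the algebra generated by the elements of $N$ which move both $o$ and $ho$ by at most $\kappa m$. By Lemma \ref{lem:disp}, it is proper if $\ell(h)>\la m/2$. Put $h_j=w_{(j-1)m}^{-1}w_{jm}$. For large $m$, the algebra $\mathcal A(h_j)$ is proper with probability at least $1/2$.

Define a decreasing sequence of subalgebras by $\mathcal E_0=\Mat_d(K)$ and
$$\mathcal E_j=\mathcal E_{j-1}\cap w_{(2j-1)m}\,\mathcal A(h_{2j})\,w_{(2j-1)m}^{-1}.$$
Let $F_j$ be the event that $\mathcal E_j$ contains a non-trivial element of $N$. An element $\eta$ as in the statement lies in $\mathcal E_J$, so it suffices to bound $\pp(F_J)$.

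Condition on the first $(2j-2)m$ increments, and suppose that $F_{j-1}$ holds. Choose $\eta\in N\setminus\{e\}$ in $w_{(2j-2)m}^{-1}\mathcal E_{j-1}w_{(2j-2)m}$. Write $h_{2j-1}=ab$, where $a$ is the product of the first $d^2$ increments of this block. Then $\mathcal E_j\ne\mathcal E_{j-1}$ as soon as
$$a^{-1}\eta a\notin b\,\mathcal A(h_{2j})\,b^{-1}.$$
The algebra on the right is independent of $a$, so by Lemma \ref{lem:escape} this has probability at least $c/2$.

The dimension can drop at most $d^2$ times, and the events $F_j$ decrease. Hence
$$\frac{cJ}2\,\pp(F_J)\le\frac c2\sum_{j=1}^J\pp(F_{j-1})\le d^2,$$
and we take $J\ge2d^2/(c\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semi}]
Fix $0<\delta<1/2$. We choose the constants in the following order:
\begin{itemize}
\item $J$ is given by Proposition \ref{prop:stab};
\item $\alpha>0$ satisfies $2J\alpha\le\delta$;
\item $L$ satisfies $H(q_L\mid\beta)\le\delta L$;
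\item $\eps>0$ satisfies $5(2J+1)\eps\le\delta\kappa\alpha$.
\end{itemize}
Let $Y_n$ and $z_n$ be given by Proposition \ref{prop:approx} for these $L$ and $\eps$. Put $m=\lfloor\alpha n\rfloor$ and $n_j=n+jm$ for $0\le j\le2J$, so that $n_j\le2n$.

Let $\mathcal D$ be the random variable consisting of the coarse trajectory $\qq_{n_{2J}}$, the element $q_n$, the variables $Y_{n_0},\dots,Y_{n_{2J}}$, and the increments $g_{n+1},\dots,g_{n_{2J}}$. By \eqref{eq:coarse} and Proposition \ref{prop:approx},
\begin{equation}\label{eq:data}
H(\mathcal D\mid\beta)\le2\delta n+LH(\mu)+o(n)+\delta nH(\mu).
\end{equation}

The points $y_j=w_n^{-1}w_{n_j}o$ and $z_{n_j}$ are determined by $(\xi,\mathcal D)$, and so is the set
$$\mathcal C=\{w\in\Gamma:\ q(w)=q_n,\ \ D(wy_j,z_{n_j})\le\kappa m/2\text{ for }0\le j\le2J\}.$$
By Markov's inequality and the choice of $\eps$, we have $\pp(w_n\in\mathcal C)\ge1-\delta$ for large $n$. If $w_n$ and $w$ both lie in $\mathcal C$, then $\eta=w_n^{-1}w$ belongs to $N$ and moves each $y_j$ by at most $\kappa m$. Applying Proposition \ref{prop:stab} to the increments after time $n$, we conclude that $\mathcal C=\{w_n\}$ with probability at least $1-2\delta$.

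By Lemma \ref{lem:list} and \eqref{eq:data},
$$\limsup_n\frac{H(w_n\mid\xi,\beta)}n\le\limsup_n\frac{H(\mathcal D\mid\beta)+H(w_n\mid\xi,\mathcal D)}n\le2\delta+\delta H(\mu)+\psi(2\delta).$$
Since $\delta$ is arbitrary, Theorem \ref{thm:K} completes the proof.
\end{proof}

\section{Groups preserving a pencil}\label{S:jonq}

To prove Theorem \ref{thm:jonq}, we first check the hypotheses of Theorem \ref{thm:semi}, and then show that $\xi$ determines $\beta$.

\subsection{Positivity of the drift}
Let $O$ be a transient orbit. The walk $w_{-n}$ has the reflected step distribution, so by Lemma \ref{lem:trans} the points $x_{-n}(v)=(w_{-n}o)_v$ stabilize at a vertex $\xi^-_v$ for each $v\in O$. Put
$$\Sigma=\{v\in O:\xi^-_v\ne\xi_v\}.$$
Then $\Sigma\circ T^k=w_k^{-1}\Sigma$.

\begin{lemma}\label{lem:lamps}
Suppose that $N$ has unbounded orbits in $X_u$ for some $u$ in the transient orbit $O$. Then $\Sigma$ is almost surely infinite, and $\la>0$.
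\end{lemma}

\begin{proof}
Choose $A$ such that each of $\xi_u$ and $\xi^-_u$ lies within distance $A$ of $o_u$ with positive probability. Choose $a\in N$ with $\ell_u(a)>2A$, and $s\geq1$ with $\pp(w_s=a)>0$. The three events
$$d_u(o_u,\xi^-_u)\le A,\qquad w_s=a,\qquad d_u(o_u,\xi_u\circ T^s)\le A$$
are independent, and together they imply $u\in\Sigma$. So $\pp(u\in\Sigma)>0$.

By ergodicity, $\#\Sigma$ is almost surely a non-zero constant. If it were finite, Poincar\'e recurrence would give $w_k^{-1}\Sigma=\Sigma$ for infinitely many $k>0$, which contradicts transience. So $\Sigma$ is infinite.

Let $F$ be the event that $u\in\Sigma$ and $w_j^{-1}u\ne u$ for all $j\ge1$. If $u\in\Sigma$, and $k\ge0$ is the last time with $w_k^{-1}u=u$, then $F$ holds for the increments shifted by $T^k$. Hence $\pp(F)>0$.

The points $w_ku$, where $k$ ranges over the times at which the shifted event $F$ holds, are distinct. At $v=w_ku$, the inequality $x_n(v)\ne o_v$ is the shift by $T^k$ of the inequality $x_{n-k}(u)\ne x_{-k}(u)$. When $k$ and $n-k$ are large, the latter agrees with $u\in\Sigma$ outside an event of small probability. Thus $\E\,\ell(w_n)\ge c_O(\pp(F)-o(1))n$.
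\end{proof}

\begin{proposition}\label{prop:rankone}
Let $d=2$ and $\operatorname{char}K=0$. Suppose that $N$ is not virtually solvable, and that $v(\varphi(a))<0$ for some $a\in N$ and $v\in M$. Then $N$ acts non-elementarily on the tree $X_v$, and \textup{(A)} and \textup{(B)} hold.
\end{proposition}

\begin{proof}
The group $N$ is Zariski dense in $\PGL_2$. So are its non-trivial normal subgroups, which gives (A). The eigenvalues of $a$ have different valuations, so $a$ is loxodromic on $X_v$. By density, $a$ has a conjugate in $N$ with no common fixed point in $\PP^1(K_v)$, so the action is non-elementary.

If $v$ is transient, (B) follows from Lemma \ref{lem:lamps}. If $v$ is recurrent, the walk $w_{\tau_j}$ on $\Gamma_v\supset N$ is non-elementary. Non-elementary random walks on countable groups of isometries of separable hyperbolic spaces have positive speed \cite{MT18}. Hence $\la\ge\la_v>0$ by Proposition \ref{prop:approx}.
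\end{proof}

\subsection{Reading the base from the configuration}
Now let $\Gamma<\J$ be as in Theorem \ref{thm:jonq}. Let $\kk\subset\C$ be a countable algebraically closed field over which $\Gamma$ is defined, and take $K=\kk(t)$ and $M=\PP^1(\kk)$. The action of $\Gamma$ on the rational sections $y=s(t)$ identifies it with a group of semilinear maps of $K^2$, with $Q<\PGL_2(\kk)$. A non-constant function $\varphi(a)$ has a pole. So Proposition \ref{prop:rankone} and Theorem \ref{thm:semi} show that $(\xi,\beta)$ is the Poisson boundary.

Let $h=\lim H(q_n)/n$ be the asymptotic entropy of the base.

\begin{lemma}\label{lem:base}
Suppose that $h>0$. Then either $Q$ has no finite orbit in $M$, or, in a suitable coordinate, $Q<\Aff(\kk)$ and $\{\infty\}$ is the only finite orbit. Moreover, for each infinite orbit $O$ there are $c>0$ and sets $\Omega_k\subset Q$ such that almost surely $q_k\in\Omega_k$ for all large $k$, and
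\begin{equation}\label{eq:decay}
\sup_{v,v'\in O}\pp(q_k\in\Omega_k,\ q_kv=v')\le e^{-ck}\qquad\text{for all large }k.
\end{equation}
In particular, $O$ is transient.
\end{lemma}

\begin{proof}
Stabilizers of points of $\PP^1$ are solvable. If $Q$ is not amenable, it therefore has no finite orbit, and $\ell^2(O)$ is weakly contained in the regular representation of $Q$. By Kesten's theorem and $\mu(e)>0$, the Markov operator on $\ell^2(O)$ has norm less than $1$. This gives \eqref{eq:decay} with $\Omega_k=Q$.

If $Q$ is amenable, it is virtually solvable by the Tits alternative. It is not virtually abelian, since $h>0$. So it fixes a point $\infty$, and it has no finite orbit in the affine line, since it would fix the barycenter. Put
$$\Omega_k=\{q\in Q:\ |q|\le Ck,\ \ \pp(q_k=q)\le e^{-hk/2}\}.$$
For large $C$, almost surely $q_k\in\Omega_k$ eventually, by the law of large numbers and the Shannon theorem \cite{KV,De}. An affine map is determined by its derivative and its value at $v$. The derivative is a homomorphism to an abelian group, so it takes polynomially many values on $\Omega_k$. This gives \eqref{eq:decay}.

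Transience follows from \eqref{eq:decay} and the Borel--Cantelli lemma.
\end{proof}

\begin{proposition}\label{prop:read}
Suppose that $h>0$, and that $N$ has unbounded orbits in $X_u$ for some $u$ whose orbit $O$ is infinite. Then $H(q_n\mid\xi)=o(n)$.
\end{proposition}

\begin{proof}
Let $S=\{v\in O:\xi_v\ne o_v\}$, and fix $\delta>0$. By Lemma \ref{lem:lamps} there is a finite set $F\subset O$ with $\pp(\#(\Sigma\cap F)\ge3)>1-\delta$. The set $w_n^{-1}S$ is the shift by $T^n$ of $\{v\in O:x_{-n}(v)\ne\xi_v\}$. Hence, for large $n$, the set $q_nF$ contains three points of $S$ with probability at least $1-2\delta$.

Choose $C$ such that $\pp(|q_n|\le Cn)\to1$, and let $A_n=\{qv:|q|\le Cn,\ v\in F\}$. Then $\#A_n\le e^{C'n}$ for some $C'$. We claim that $\pp(\#(S\cap A_n)\le n^2)\to1$.

Indeed, $S\subset\bigcup_{k\ge0}q_k\supp g_{k+1}$. Put $k_0=\lceil(C'+1)n/c\rceil$. Since $g_{k+1}$ is independent of $q_k$, the bound \eqref{eq:decay} gives
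$$\sum_{k\ge k_0}\pp(q_k\in\Omega_k,\ q_k\supp g_{k+1}\text{ meets }A_n)\le\E(\#\supp g_1)\,e^{C'n}\sum_{k\ge k_0}e^{-ck}\longrightarrow0.$$
So, with probability tending to $1$, only the times $k<k_0$ contribute to $S\cap A_n$. They contribute $O(n)$ points on average, and the claim follows.

Let $\mathcal C$ be the set of $q\in Q$ which map some three distinct points of $F$ into $S\cap A_n$. It is determined by $\xi$. A M\"obius map is determined by the images of three points. So, for large $n$, we have $q_n\in\mathcal C$ and $\#\mathcal C\le(\#F)^3n^6$ with probability at least $1-3\delta$. Now apply Lemma \ref{lem:list}, and let $\delta\to0$.
\end{proof}

\subsection{A single fiber}
It remains to consider the case where $N$ is unbounded only over a fixed point of the base. A loxodromic element $a$ of a group acting on a hyperbolic space is \emph{WPD} if, for every point $x$ and every $r>0$, there is $j\geq1$ such that only finitely many group elements move both $x$ and $a^jx$ by at most $r$. It is enough to check this for one point $x$.

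\begin{theorem}[Maher--Tiozzo \cite{MT21}]\label{thm:MT}
Let a countable group act non-elementarily on a hyperbolic space, with a WPD element. For every generating measure with finite entropy and finite logarithmic moment, the Gromov boundary with the hitting measure is the Poisson boundary.
\end{theorem}

\begin{proposition}\label{prop:single}
Suppose that $Q<\Aff(\kk)$, and that $N$ has bounded orbits in $X_p$ for all $p\ne\infty$. Then $\xi_\infty$ is the Poisson boundary.
\end{proposition}

\begin{proof}
Let $a\in N$ have non-constant $\varphi(a)$. Its only pole is $\infty$, so the action on $X_\infty$ is non-elementary and $a$ is loxodromic. By Theorem \ref{thm:MT}, it suffices to show that $a$ is WPD for the action of $\Gamma$ on $X_\infty$.

We first claim that there is $C$ such that
\begin{equation}\label{eq:oneplace}
\ell(g)\le\ell_\infty(g)+C\qquad\text{for all }g\in\Gamma.
\end{equation}
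Let $Z\subset N$ be a finite set which generates $\Mat_2(K)$, and let $R=\max_Z\ell$. Let $y=(y_p)_{p\ne\infty}$ be any family of $N$-fixed points $y_p\in X_p$; such families exist by hypothesis. Replacing finitely many coordinates of $o$ by those of $y$ gives a point which $Z$ moves by at most $R$. So $\sum_{p\ne\infty}d_p(o_p,y_p)\le C_2R$ by Lemma \ref{lem:disp}. As $N$ is normal, the same bound holds for $gy$. The triangle inequality gives \eqref{eq:oneplace} with $C=2C_2R$.

Next, the ratio of the eigenvalues of $a$ is a non-constant algebraic function with no zeros or poles over the affine line. So it does not lie in $K$, and the algebra $E=K[a]$ is a quadratic extension of $K$. The point $\infty$ splits in $E$, because the eigenvalues have different valuations there. By the Riemann--Hurwitz formula, $E/K$ has at least two branch points, all in the affine line.

Fix $r>0$, and let $\Theta_j$ be the set of $\theta\in\Gamma$ which move both $o_\infty$ and $a^jo_\infty$ by at most $r$. For $\theta\in\Theta_j$, the elements $a$ and $\theta a\theta^{-1}$ move these two points by at most $\ell_\infty(a)+2r$. Apply \eqref{eq:oneplace} to these two elements and to their conjugates by $a^{j}$. It shows that they move $o$ and $a^jo$ by at most $\ell_\infty(a)+2r+C$.

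Choose $j$ such that $\ell(a^j)>C_2(\ell_\infty(a)+2r+C)$. By Lemma \ref{lem:disp}, the algebra generated by $a$ and $\theta a\theta^{-1}$ is proper. It is a vector space over $E$, so it equals $E$. Thus conjugation by $\theta$ is an automorphism of $E$, which extends the automorphism $q(\theta)$ of $K$.

The affine map $q(\theta)$ permutes the branch points, so only finitely many automorphisms of $E$ occur. If $\theta_1,\theta_2\in\Theta_j$ induce the same one, then $\theta_1^{-1}\theta_2\in N$ centralizes $E$, so it is the class of some $b\in E^\times$. This class is determined by the eigenvalue ratio $b/\bar b$, where the bar denotes Galois conjugation. The ratio has no zeros or poles over the affine line, because $N$ is bounded there. Its orders at the two points over $\infty$ are bounded in terms of $r$. They determine it up to a constant of norm one, that is, up to sign. Hence $\Theta_j$ is finite.
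\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jonq}]
We know that $(\xi,\beta)$ is the Poisson boundary. If $h=0$, or if the hypothesis of Proposition \ref{prop:read} holds, then $H(q_n\mid\xi)=o(n)$ and we conclude by Lemma \ref{lem:drop}. Otherwise $h>0$, and $N$ is bounded at every point with infinite orbit. Since $N$ is unbounded at a pole of $\varphi(a)$, there is a finite orbit. By Lemma \ref{lem:base}, Proposition \ref{prop:single} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:higher}]
The case $n=2$ is Theorem \ref{thm:jonq}. For $n>2$, take $\kk$ as above, let $K=\kk(t_1,\dots,t_{n-1})$, and regard $K$ as a function field in the variable $t_{n-1}$ over $\kk(t_1,\dots,t_{n-2})$. The group $\Gamma_{n-1}$ preserves this subfield, so it permutes the corresponding valuations $\deg(P)\ord_P$. By hypothesis some $\varphi(a)$ has a pole at one of them. Proposition \ref{prop:rankone} and Theorem \ref{thm:semi} apply with $Q=\Gamma_{n-1}$, and we conclude by induction.
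\end{proof}

\section{Linear groups}\label{S:lin}

In this section we treat case (3) of Theorem \ref{thm:cremona}. To check (B) over a field which is not locally compact, we compare it with a local field, by an embedding argument like that of Cassels \cite{Cas}.

\begin{lemma}\label{lem:padic}
Let $K$ be a function field in one variable over a finitely generated field $\kk$ of characteristic $0$, with its usual valuations. Let $\Gamma<\SL_d(K)$ be finitely generated and absolutely irreducible, with connected Zariski closure. If $\tr\gamma$ has a pole for some $\gamma\in\Gamma$, then $\la>0$.
\end{lemma}

\begin{proof}
Let $v$ be a pole of $\tr\gamma$, with valuation ring $\mathcal O$ and uniformizer $\pi$. Take a finitely generated normal subring $R\subset\mathcal O$, with fraction field $K$, which contains $\pi$ and a transcendence basis of $\kk$ over $\Q$. The prime $R\cap\pi\mathcal O$ has height one, and the localization of $R$ at it is $\mathcal O$. After inverting an element outside this prime, we may assume that:
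\begin{itemize}
\item $R$ is smooth over $\Z$, and $R\cap\pi\mathcal O=\pi R$;
\item $\Gamma<\SL_d(R[1/\pi])$, and $\tr\gamma\in\pi^{-s}R^\times$ for some $s\ge1$.
\end{itemize}

Let $\mathfrak m$ be a maximal ideal of $R$ containing $\pi$. The completion of $R$ at $\mathfrak m$ is a power series ring $W[[T_1,\dots,T_r]]$, where $W$ is the ring of integers of an unramified extension of some $\Q_p$. A non-zero power series vanishes on a closed nowhere dense subset of $(pW)^r$, and $R$ is countable. By Baire's theorem, evaluation at some point is an injective homomorphism $\iota:R\to W$ with $\iota(\mathfrak m)\subset pW$. It extends to an embedding of $K$ in a local field.

We have $|\iota\pi|<1$, so $|\iota\tr\gamma|>1$. Thus $\iota(\Gamma)$ is unbounded and strongly irreducible. By Furstenberg's theorem for local fields \cite[Chapter 4]{BQ}, a generating random walk with finite first moment on such a subgroup of $\SL_d$ satisfies $\lim\frac1n\log\|\iota(w_n)\|>0$.

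Finally, each non-zero $x\in R[1/\pi]$ lies in $\pi^{\ord_v(x)}R$, so $|\iota x|\le|\iota\pi|^{\ord_v(x)}$. Hence $\log\|\iota(w_n)\|$ is at most a constant times $\log\|w_n\|_{o_v}$, and so at most a constant times $\ell_v(w_n)$.
\end{proof}

\begin{proposition}\label{prop:linear}
Suppose that $\Gamma$ has no infinite solvable normal subgroup, and has a complex linear representation with finite kernel. Then the Poisson boundary is as described in case \textup{(3)} of Theorem \ref{thm:cremona}.
\end{proposition}

\begin{proof}
Let $G$ be the Zariski closure of the image, and let $\Gamma_0<\Gamma$ be the preimage of its identity component $G^\circ$. The law of the first return to $\Gamma_0$ is generating, has finite first moment, and has the same Poisson boundary as $\mu$ \cite{Fu71}. We now let $w_n$ denote the walk with this step distribution.

The adjoint semisimple quotient of $G^\circ$ is a product of simple groups $G_i$. The kernel of $\Gamma_0\to\prod_iG_i$ is virtually solvable and normal in $\Gamma$. Its solvable radical is normal in $\Gamma$ as well, so the kernel is finite. Let $\Gamma_i<G_i$ be the projections, with walks $w_n^{(i)}$ and Poisson boundaries $B_i$. Then
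$$H(w_n\mid(B_i)_i)\le O(1)+\sum_iH(w_n^{(i)}\mid B_i)=o(n).$$
By Theorem \ref{thm:K}, it suffices to treat each $\Gamma_i$. We view it in $\SL_d(\C)$ through the adjoint representation. Every non-trivial normal subgroup of $\Gamma_i$ is Zariski dense in $G_i$, hence absolutely irreducible.

Suppose that all traces are algebraic. Since the trace form is non-degenerate, the $\overline\Q$-span of $\Gamma_i$ is a form of $\Mat_d(\C)$. So $\Gamma_i$ embeds in $\GL_d$ of a number field, and then in some $\GL_{d'}(\Q)$. By the theorem of Brofferio and Schapira \cite{BS}, the Poisson boundary of a walk with finite first moment on such a group is a product of flag varieties over $\R$ and the fields $\Q_p$. A factor is trivial if the group is bounded at $p$, so only finitely many occur.

Otherwise, let $K$ be the field generated by the matrix entries, and choose a transcendence basis of $K$ which contains a trace. Then $K$ is a function field in one variable over the field generated by the rest of the basis, and this trace has a pole. By Lemma \ref{lem:padic}, Theorem \ref{thm:semi} applies to $\Gamma_i<\PGL_d(K)$, with $Q$ trivial. Every orbit in $M$ is a single point, and finitely many are active. For each of these, ergodicity shows that $\xi_v$ lies almost surely in a single orbit of $\PGL_d(K_v)$ in $\partial X_v$, which is a flag variety.
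\end{proof}

\section{Subgroups of the Cremona group}\label{S:crem}

We can now prove Theorem \ref{thm:cremona}. Let $\mathcal T=\GL_2(\Z)\ltimes(\C^*)^2$ be the normalizer of the diagonal torus in $\Bir(\PP^2)$. By a \emph{torus} we mean a conjugate of $(\C^*)^2$. We use the following facts; see \cite[Sections 2 and 3]{Ur} for an exposition, and \cite[Section 1]{MT21} for the last assertion.

\begin{enumerate}
\item[(a)] A subgroup has bounded degree if and only if it fixes a point of $\HH$. In that case it is linear \cite{BF}.
\item[(b)] A finitely generated subgroup without loxodromic elements has bounded degree, or is conjugate into $\J$, or acts by automorphisms on a Halphen surface. In the last case it is virtually solvable \cite{Ca}.
\item[(c)] A subgroup which contains a loxodromic element, and has an infinite normal subgroup of bounded degree, is conjugate into $\mathcal T$ (Cantat's appendix to \cite{DP}).
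\item[(d)] Every loxodromic element $g$ is \emph{rigid}: there is $\eps>0$ such that, if $h\in\Bir(\PP^2)$ and $h\Ax(g)$ stays $\eps$-close to a sufficiently long segment of the axis $\Ax(g)$, then $h\Ax(g)=\Ax(g)$. Moreover, $g$ is WPD unless it is conjugate into $\mathcal T$ \cite{SB}.
\end{enumerate}

We include a proof of the following standard consequence.

\begin{lemma}\label{lem:toric}
If $\Gamma<\Bir(\PP^2)$ contains a loxodromic element but no WPD element, then it is conjugate into $\mathcal T$.
\end{lemma}

\begin{proof}
By (d), each loxodromic $f\in\Gamma$ normalizes a torus $T_f$. The fixed set of $T_f$ in $\HH$ is non-empty, closed, convex and $f$-invariant, so it contains $\Ax(f)$. By (c), the pointwise stabilizer of $\Ax(f)$ is conjugate into $\mathcal T$. Divisible subgroups of $\mathcal T$ lie in $(\C^*)^2$, so $T_f$ is the only torus which fixes $\Ax(f)$ pointwise.

Let $g\in\Gamma$ be loxodromic, let $h\in\Gamma$, and put $g'=hgh^{-1}$. It suffices to show that $T_{g'}=T_g$, since then $h$ normalizes $T_g$. This is clear if the two axes coincide. Otherwise they have no common endpoint, by rigidity. For large $n$ the element $f=g^ng'^n$ is then loxodromic, and its axis passes arbitrarily close to arbitrarily long segments of both $\Ax(g)$ and $\Ax(g')$. By rigidity, $T_f$ preserves these two lines. It is divisible and has bounded orbits, so it fixes them pointwise. Hence $T_g=T_f=T_{g'}$.
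\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cremona}]
By hypothesis, every virtually solvable normal subgroup of $\Gamma$ is finite. By Proposition \ref{prop:linear}, we are in case (3) whenever $\Gamma$ has a linear representation with finite kernel.

Suppose that $\Gamma$ contains a WPD element. It is infinite, so it is not virtually cyclic, and therefore it is non-elementary \cite{BeF}. Theorem \ref{thm:MT} gives case (1). If $\Gamma$ contains a loxodromic element but no WPD element, then by Lemma \ref{lem:toric} it maps to $\GL_2(\Z)$ with abelian, hence finite, kernel. This is case (3).

Suppose now that $\Gamma$ has no loxodromic element. By (a) and (b), we may assume that $\Gamma<\J$. If $N=\Gamma\cap\PGL_2(\C(t))$ is virtually solvable, then it is finite, and the map $\Gamma\to\PGL_2(\C)$ gives case (3). If $N$ is not virtually solvable and some $\varphi(a)$, $a\in N$, is non-constant, then Theorem \ref{thm:jonq} gives case (2).

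In the remaining case, $N$ is Zariski dense in $\PGL_2$, and $\tr\Ad(a)=\varphi(a)-1$ lies in $\C$ for all $a\in N$. The group $\Ad(N)$ spans $\Mat_3(\C(t))$, and the trace form is non-degenerate, so the $\C$-span $V$ of $\Ad(N)$ has dimension $9$. The group $\Gamma$ acts $\C$-linearly on $V$ by conjugation. The kernel of $\Gamma\to\GL(V)\times\PGL_2(\C)$ is the center of $N$, which is trivial. So we are again in case (3).
\end{proof}

\begin{thebibliography}{CFFT}

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem[BeF]{BeF} M. Bestvina and K. Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. 6 (2002).

\bibitem[BF]{BF} J. Blanc and J.-P. Furter, \emph{Topologies and structures of the Cremona groups}, Ann. of Math. 178 (2013).

\bibitem[Br]{Br} E. Breuillard, \emph{A height gap theorem for finite subsets of $\GL_d(\overline\Q)$ and nonamenable subgroups}, Ann. of Math. 174 (2011).

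\bibitem[BS]{BS} S. Brofferio and B. Schapira, \emph{Poisson boundary of $\GL_d(\Q)$}, Israel J. Math. 185 (2011).

\bibitem[Ca]{Ca} S. Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. 174 (2011).

\bibitem[Cas]{Cas} J. W. S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. 14 (1976).

\bibitem[CFFT]{CFFT} K. Chawla, B. Forghani, J. Frisch and G. Tiozzo, \emph{The Poisson boundary of hyperbolic groups without moment conditions}, arXiv:2209.02114.

\bibitem[Co]{Co} Y. Cornulier, \emph{Nonlinearity of some subgroups of the planar Cremona group}, arXiv:1701.00275.

\bibitem[DP]{DP} T. Delzant and P. Py, \emph{K\"ahler groups, real hyperbolic spaces and the Cremona group}, with an appendix by S. Cantat, Compos. Math. 148 (2012).

\bibitem[De]{De} Y. Derriennic, \emph{Quelques applications du th\'eor\`eme ergodique sous-additif}, Ast\'erisque 74 (1980).

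\bibitem[DM]{DM} E. B. Dynkin and M. B. Maljutov, \emph{Random walk on groups with a finite number of generators}, Soviet Math. Dokl. 2 (1961).

\bibitem[EMO]{EMO} A. Eskin, S. Mozes and H. Oh, \emph{On uniform exponential growth for linear groups}, Invent. Math. 160 (2005).

\bibitem[FT]{FT} B. Forghani and G. Tiozzo, \emph{Random walks of infinite moment on free semigroups}, arXiv:1712.00860.

\bibitem[FS]{FS} J. Frisch and E. Silva, \emph{The Poisson boundary of wreath products}, arXiv:2310.10160.

\bibitem[Fu63]{Fu63} H. Furstenberg, \emph{A Poisson formula for semi-simple Lie groups}, Ann. of Math. 77 (1963).

\bibitem[Fu71]{Fu71} H. Furstenberg, \emph{Random walks and discrete subgroups of Lie groups}, Advances in Probability and Related Topics, Vol. 1, Dekker, 1971.

\bibitem[Ka]{Ka} V. A. Kaimanovich, \emph{The Poisson formula for groups with hyperbolic properties}, Ann. of Math. 152 (2000).

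\bibitem[KV]{KV} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).

\bibitem[KM]{KM} A. Karlsson and G. A. Margulis, \emph{A multiplicative ergodic theorem and nonpositively curved spaces}, Comm. Math. Phys. 208 (1999).

\bibitem[Le]{Le} F. Ledrappier, \emph{Poisson boundaries of discrete groups of matrices}, Israel J. Math. 50 (1985).

\bibitem[LPU]{LPU} A. Lonjou, P. Przytycki and C. Urech, \emph{Finitely generated subgroups of algebraic elements of plane Cremona groups are bounded}, arXiv:2307.01334.

\bibitem[LP]{LP} R. Lyons and Y. Peres, \emph{Poisson boundaries of lamplighter groups: proof of the Kaimanovich--Vershik conjecture}, J. Eur. Math. Soc. 23 (2021).

\bibitem[MT18]{MT18} J. Maher and G. Tiozzo, \emph{Random walks on weakly hyperbolic groups}, J. Reine Angew. Math. 742 (2018).

\bibitem[MT21]{MT21} J. Maher and G. Tiozzo, \emph{Random walks, WPD actions, and the Cremona group}, Proc. Lond. Math. Soc. 123 (2021).

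\bibitem[Ne]{Ne} A. Nerri\`ere, \emph{Random products of birational maps: equidistribution of preimages of curves}, arXiv:2605.19803.

\bibitem[Pa]{Pa} A. Parreau, \emph{Immeubles affines: construction par les normes et \'etude des isom\'etries}, Contemp. Math. 262 (2000).

\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Some effectivity questions for plane Cremona transformations}, arXiv:1311.6608.

\bibitem[Ur]{Ur} C. Urech, \emph{Subgroups of elliptic elements of the Cremona group}, arXiv:1802.08485.

\end{thebibliography}

\end{document}
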